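\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ea}{\mathsf{a}}
\newcommand{\eb}{\mathsf{b}}
\newcommand{\ec}{\mathsf{c}}
\newcommand{\ed}{\mathsf{d}}
\newcommand{\ey}{\mathsf{y}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\hD}{\widehat{D}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dist}{dist}
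\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spa}{span}

\begin{document}
\title[Naimark's problem and separable $C^*$-algebras]
{Counterexamples to Naimark's problem with prescribed separable structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that every separable $C^*$-algebra $D$ is contained in
an inductive limit of copies of $D$ which has the same ideals,
$K$-theory and traces as $D$, and whose irreducible representations
are determined by their kernels.
Thus every simple separable non-elementary $C^*$-algebra
is the local model of a counterexample to Naimark's problem.
In particular, there are locally finite dimensional counterexamples.
\end{abstract}

\maketitle

\section{Introduction}

We work in ZFC, and put $\cc=2^{\aleph_0}$.
For a primitive ideal $I$ of a $C^*$-algebra $A$,
let $\nu_A(I)$ be the number of unitary equivalence classes
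of irreducible representations of $A$ with kernel $I$.
A $C^*$-algebra is {\em elementary} if it is isomorphic to
the algebra of all compact operators on a Hilbert space.

\begin{definition}
A {\em counterexample to Naimark's problem} is a non-elementary
$C^*$-algebra which has exactly one irreducible representation
up to unitary equivalence.
\end{definition}

Such an algebra is simple, and it cannot be separable:

\begin{proposition}[Glimm \cite{G}]\label{Glimm}
A separable $C^*$-algebra $D$ is of type {\rm I} if and only if
$\nu_D(J)=1$ for all $J\in\Prim D$.
If $D$ is separable, simple and non-elementary, then $\nu_D(0)=\cc$.
\end{proposition}

When a theorem on separable $C^*$-algebras fails in general,
one asks whether a good local structure can replace separability.
For the theorem that prime algebras are primitive,
Weaver \cite{W} found the first counterexample,
and Katsura \cite{K} found one which is an AF-algebra.
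As in \cite{K}, an {\em AF-algebra} is the closure of a directed union
of finite dimensional subalgebras, and an algebra is
{\em locally finite dimensional} if each of its finite subsets
can be approximated by finite dimensional subalgebras.
Farah and Katsura \cite{FK} proved that the two notions agree
for algebras of density at most $\aleph_1$, and differ in general.

The first counterexample to Naimark's problem is due to
Akemann and Weaver \cite{AW}, who assumed Jensen's principle $\diamondsuit$.
Under the same axiom, Farah and Hirshberg \cite{FH} obtained
simple AF-algebras, and inductive limits of copies of $\mathcal{O}_2$,
with any prescribed countable number of irreducible representations,
and Vaccaro \cite{V} realized every metrizable Choquet simplex
as the trace space of a counterexample.
Calder\'on and Farah \cite{CF} weakened the axiom.
In the other direction, no AF graph algebra is a counterexample \cite{ST}.
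Counterexamples in ZFC were found in 2026 by Tanaka \cite{T}
and in \cite{O}.

\begin{example}[Tanaka \cite{T}]\label{Tanaka}
Let the CAR algebra act on the direct sum $\bigoplus_iH_i$
of its inequivalent irreducible representations, and fix an index $0$.
For each $i\neq0$, Tanaka adjoins a unitary $L_i$ which is the sum of
a strong limit of elements of the CAR algebra
and a rank one operator from $H_i$ to $H_0$.
The result is a counterexample to Naimark's problem.
It is not locally finite dimensional, because its $K_1$-group is non-zero:
the projection onto $H_i$ commutes with the algebra modulo compact operators,
and the compression of $L_i$ to $H_i$ has index one.
\end{example}

We show that no local structure at all can replace separability
in Proposition \ref{Glimm}.
The following notion says that a large algebra
has the same separable structure as a given one.

\begin{definition}\label{modeled}
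Let $D$ be a separable $C^*$-subalgebra of $A$.
We say that $A$ is {\em modeled on} $D$ if there is a family $\cC$
of separable $C^*$-subalgebras of $A$ containing $D$ such that
\begin{enumerate}
\item[(a)] every separable subset of $A$ is contained in a member of $\cC$;
\item[(b)] the closure of the union of an increasing sequence in $\cC$
belongs to $\cC$;
\item[(c)] for each $C\in\cC$, the inclusion $D\to C$ is approximately
unitarily equivalent to an isomorphism of $D$ onto $C$.
\end{enumerate}
\end{definition}

In this case $A$ is a directed union of copies of $D$,
and the inclusion $D\subset A$ induces isomorphisms
of ordered $K$-theory and of tracial state spaces.
Moreover $A$ and $D$ have the same first order theory,
because the separable elementary submodels of $A$ also satisfy (a) and (b),
and two such families intersect (see \cite{F}).

\begin{theorem}\label{main}
Let $D$ be a separable $C^*$-algebra.
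For each $J\in\Prim D$, let $m(J)$ be a cardinal with
$1\leq m(J)\leq\nu_D(J)$.
Then there is a $C^*$-algebra $A$ of density at most $\cc$,
modeled on $D$, such that $I\mapsto I\cap D$ is a homeomorphism
of $\Prim A$ onto $\Prim D$ and
\[
\nu_A(I)=m(I\cap D)\qquad\text{for all $I\in\Prim A$.}
\]
\end{theorem}

Taking $m=1$, we get the following.
The second assertion uses the L\"owenheim--Skolem theorem.

\begin{corollary}\label{cor1}
On every simple separable non-elementary $C^*$-algebra
there is modeled a counterexample to Naimark's problem.
Every $C^*$-algebra is elementarily equivalent to one
whose irreducible representations are determined by their kernels.
\end{corollary}

For instance, there are counterexamples modeled on the Jiang--Su algebra,
on the Cuntz algebras, on the irrational rotation algebras,
and on $C^*_r(F_2)$.
The Elliott invariant of every unital simple separable
infinite dimensional $C^*$-algebra occurs,
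so the result on trace spaces quoted above holds in ZFC.
As far as we know, Corollary \ref{cor1} is new even under $\diamondsuit$.
For AF-algebras we obtain the next statement.

\begin{corollary}\label{cor2}
Let $D$ be a simple separable non-elementary AF-algebra,
and let $1\leq m\leq\cc$.
There is a simple locally finite dimensional $C^*$-algebra
which has the same scaled ordered $K_0$-group as $D$
and exactly $m$ classes of irreducible representations.
If the continuum hypothesis holds, it is an AF-algebra.
\end{corollary}

The last assertion follows from the theorem of \cite{FK} quoted above.
We do not know whether the continuum hypothesis can be removed from it.

The proof of Theorem \ref{main} repeats one operation,
which makes two irreducible representations equivalent
and changes just one other.
That a new generator should lie in the weak closure of the old algebra
in all but a few representations is Tanaka's idea \cite{T}.
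As Example \ref{Tanaka} suggests, gluing alone changes $K$-theory
(compare \cite{Pu}).
We cancel this change by splitting a third representation.
Section \ref{Sec:model} does this for one explicit AF-algebra.
In Section \ref{Sec:glue} we transplant it
into an arbitrary $C^*$-algebra along a closed projection,
and prove that the new elements can be approximately conjugated
back into the old algebra.
This is in the spirit of the absorption theorem
for AF equivalence relations \cite{GMPS}, which we do not use.
The closed projections are produced in Section \ref{Sec:window}
by a variant of Glimm's construction \cite{G},
phrased in terms of the telescopes of Loring and Pedersen \cite{LP}.
The iteration is carried out in Section \ref{Sec:proof}.

\section{Collapsible inclusions}\label{Sec:coll}

Until the last paragraph of the proof of Theorem \ref{main},
all $C^*$-algebras and inclusions are unital,
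except for ideals and hereditary subalgebras.
For $C\subset B$ we regard $C^{**}$ as the weak$^*$ closure of $C$ in $B^{**}$,
and we extend representations and functionals normally.
General references are \cite{D,Pe}.

A non-zero projection $p\in B^{**}$ is minimal if and only if $pBp=\C p$.
It then gives an irreducible representation $\pi_p$ of $B$
on the Hilbert space $Bp$,
and this is the only irreducible representation which does not vanish on $p$.
Two minimal projections $p,q$ are equivalent
if and only if $pBq\neq0$, if and only if $\pi_p$ and $\pi_q$ are equivalent.

\begin{definition}
Let $C\subset B$, and let $z$ be a central projection of $C^{**}$.
An element $x\in B^{**}$ is {\em regular off $z$} (over $C$)
if $(1-z)x$ and $x(1-z)$ belong to $C^{**}$.
\end{definition}

These elements commute with $z$ and form a von Neumann algebra.
If all of $B$ is regular off $z$,
then $z$ is central in $B^{**}$ and $(1-z)B^{**}=(1-z)C^{**}$.

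A projection $P\in B^{**}$ is {\em closed}
if an approximate unit $(u_\lambda)$ of $L\cap L^*$ increases to $1-P$,
where $L=\{b\in B\mid bP=0\}$.
Finite sums of orthogonal minimal projections are closed,
and so is a projection which is the infimum of a decreasing sequence in $B_+$.
We record four standard consequences of the Hahn--Banach theorem.

\begin{lemma}\label{HB}
Let $x\in B$, and let $P$, $(u_\lambda)$ be as above.
\begin{enumerate}
\item $\dist(x,C^{**})=\dist(x,C)$ for $C\subset B$.
\item If a net in a Banach space $Y$ converges weak$^*$
to an element of $Y^{**}$ of norm less than $\delta$,
then some convex combination of the net has norm less than $\delta$.
\item $\|(1-u_\lambda)x(1-u_\lambda)\|\to\|PxP\|$.
\item If $V\subset B$ is a subspace and $PxP$ is in the weak$^*$ closure
of $PVP$, then $PxP$ is in its norm closure.
\end{enumerate}
\end{lemma}

\begin{proof}
Separation by a functional gives (1) and (2).
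The elements $x_\lambda=(1-u_\lambda)x(1-u_\lambda)$ lie in $x+L+L^*$
and converge weak$^*$ to $PxP$.
By (2), $\dist(x,L+L^*)=\|PxP\|$.
Since $\|b(1-u_\lambda)\|\to0$ for $b\in L$, we get (3).
If $\psi\in B^*$ vanishes on $V+L+L^*$, then $\psi=\psi(P\,\cdot\,P)$,
and so $\psi(x)=0$ in the situation of (4).
Hence $x$ is in the norm closure of $V+L+L^*$, which gives (4).
\end{proof}

\begin{definition}
An inclusion $B\subset A$ is {\em collapsible} if,
for all finite sets $G\subset B$, $F\subset A$ and all $\e>0$,
there is a unitary $u\in A$ such that
\[
\|ugu^*-g\|<\e\quad(g\in G),\qquad \dist(uxu^*,B)<\e\quad(x\in F).
\]
\end{definition}

It is enough to check this for $F$ contained in a set
which generates $A$ together with $B$.
A composition of two collapsible inclusions is collapsible.
If $B\subset A_\xi$ is collapsible for each member of an increasing chain,
then so is $B\subset\overline{\bigcup_\xi A_\xi}$.

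\begin{lemma}\label{coll}
Let $D\subset A$ be collapsible, with $D$ separable.
Then $A$ is modeled on $D$.
The map $I\mapsto I\cap D$ is an isomorphism of ideal lattices,
and restricts to a homeomorphism of $\Prim A$ onto $\Prim D$.
\end{lemma}

\begin{proof}
Let $\cC$ consist of the separable $C$ with $D\subset C\subset A$
such that $D\subset C$ is collapsible.
It satisfies (b) of Definition \ref{modeled}.
We get (a) by adjoining countably many unitaries countably many times.
Condition (c) is Elliott's one-sided intertwining
(Proposition 2.3.5 of \cite{R}), which states that
a collapsible inclusion of separable $C^*$-algebras
is approximately unitarily equivalent to an isomorphism.

Let $I$ be an ideal of $A$ and $x\in I$.
If $\|uxu^*-d\|<\e$ with $d\in D$,
then $\dist(d,I\cap D)=\dist(d,I)<\e$.
Hence $I$ is generated by $I\cap D$.
Next let $J$ be an ideal of $D$, and suppose that $d\in D$ is close to
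a finite sum $\sum_ix_id_iy_i$ with $d_i\in J$ and $x_i,y_i\in A$.
Conjugating by a unitary which almost fixes $d,d_i$
and moves $x_i,y_i$ close to $D$, we see that $d$ is close to $J$.
Thus the ideal of $A$ generated by $J$ meets $D$ in $J$.

If $I$ is primitive, then $I\cap D$ is prime,
and so it is primitive because $D$ is separable.
If $J=I\cap D$ is primitive, we extend a pure state of $D/J$
with faithful GNS representation to a pure state of $A/I$.
The corresponding primitive ideal of $A$ meets $D$ in $J$, so it is $I$.
\end{proof}

\section{An inclusion of two AF-algebras}\label{Sec:model}

Consider the graph with vertices $0,1$ and five edges
\[
\ea\colon0\to0,\qquad \ec\colon0\to1,\qquad \ed\colon1\to0,\qquad
\eb,\ey\colon1\to1.
\]
Paths are written from left to right,
and $r(\mu)$ is the vertex at which a path $\mu$ ends.

\begin{definition}
For $n\geq1$, let $M_n$ be the finite dimensional $C^*$-algebra
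with matrix units $e_{\mu,\nu}$, where $\mu,\nu$ are paths of length $n$
and $r(\mu)=r(\nu)$. Put $M_0=\C$ and $p_\mu=e_{\mu,\mu}$.
We embed $M_n$ into $M_{n+1}$ by
$e_{\mu,\nu}=\sum_{\ee}e_{\mu\ee,\nu\ee}$,
where $\ee$ runs over the edges leaving $r(\mu)$.
Let $M$ be the inductive limit.
\end{definition}

\begin{definition}
A {\em marked path} is a pair $(\mu,i)$ with $0\leq i\leq r(\mu)$.
Let $N_n$ be the finite dimensional $C^*$-algebra
with one matrix unit $f^i_{\mu,\nu}$ for each two marked paths
$(\mu,i)$, $(\nu,i)$ of length $n$ with the same mark.
Each marked path has an ordered list of children:
\[
\begin{array}{l|lll}
(\mu,0),\ r(\mu)=0 & (\mu\ea,0) & (\mu\ec,1) & (\mu\ec,0)\\
(\mu,0),\ r(\mu)=1 & (\mu\eb,0) & (\mu\eb,1) & (\mu\ey,0)\\
(\mu,1) & (\mu\ey,1) & (\mu\ed,0) &
\end{array}
\]
Every marked path of length $n+1$ occurs exactly once as a child.
We embed $N_n$ into $N_{n+1}$ by sending the matrix unit of two marked paths
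to the sum over $k$ of the matrix units of their $k$-th children.
Let $N$ be the inductive limit.
\end{definition}

The formula $e_{\mu,\nu}=\sum_{i\leq r(\mu)}f^i_{\mu,\nu}$
gives inclusions $M_n\subset N_n$.
The table shows that they are compatible with the embeddings,
so that $M\subset N$.
Both $M$ and $N$ are simple, since all multiplicities are positive.

\begin{lemma}\label{fd}
Let $n\geq1$.
\begin{enumerate}
\item If two unital $*$-homomorphisms from $N_n$
to a finite dimensional $C^*$-algebra agree on $M_n$,
then they are conjugate by $\exp(ik)$ for a self-adjoint $k$
with $\|k\|\leq4$ which commutes with the image of $M_n$.
\item There is a $*$-homomorphism $\gamma_n\colon N_n\to M_{n+1}$
which is the identity on $M_n$.
\item There is a self-adjoint $k\in M_n'\cap N$ with $\|k\|\leq4$
such that $\Ad\exp(ik)$ maps $N_n$ into $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha_0,\alpha_1\in K_0(M_n)$, $\alpha'_0,\alpha'_1\in K_0(M_{n+1})$
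and $\beta_0,\beta_1\in K_0(N_n)$ be the classes of the minimal projections,
indexed by vertices and by marks.
The inclusion $M_n\subset N_n$ sends $\alpha_0$ to $\beta_0$
and $\alpha_1$ to $\beta_0+\beta_1$, so it is bijective on $K_0$.
Hence the two maps in (1) agree on $K_0$, and are conjugate by a unitary.
This unitary commutes with the image of $M_n$, and we take a logarithm.

The inclusion $M_n\subset M_{n+1}$ sends $\alpha_0$ to $\alpha_0'+\alpha_1'$
and $\alpha_1$ to $\alpha_0'+2\alpha_1'$.
It therefore factors on $K_0$ through the positive map
$\beta_0\mapsto\alpha_0'+\alpha_1'$, $\beta_1\mapsto\alpha_1'$.
This map is induced by a unital $*$-homomorphism,
and a unitary conjugate of it satisfies (2).
We get (3) by applying (1) to $\gamma_n$
and the inclusion $N_n\subset N_{n+1}$.
\end{proof}

For a loop $\ee\in\{\ea,\eb,\ey\}$,
put $P_\ee=\inf_np_{\ee^n}\in M^{**}$.
These are three inequivalent minimal projections of $M^{**}$.
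If $\mu\ee$ is a path, then
$p_{\mu\ee^\infty}=\inf_kp_{\mu\ee^k}$ is equivalent to $P_\ee$.
Let $z$ be the central cover of $P_\ea+P_\eb+P_\ey$ in $M^{**}$.

\begin{lemma}\label{model}
The algebra $N$ is regular off $z$ over $M$.
In $N^{**}$, the projections $P_\ea$ and $P_\eb$ are minimal and equivalent,
and $\dim P_\ey NP_\ey\leq2$.
\end{lemma}

\begin{proof}
For paths of the same length with $r(\mu)=1$ and $r(\nu)=0$,
put $q_\mu=f^0_{\mu,\mu}$ and $s_{\mu,\nu}=f^0_{\mu,\nu}$.
These elements and $M$ generate $N$. The table gives
\begin{align*}
q_\mu&=p_{\mu\eb}+q_{\mu\ey},\\
s_{\mu,\nu}&=s_{\mu\eb,\nu\ea}
+(p_{\mu\eb}-q_{\mu\eb})e_{\mu\eb,\nu\ec}+q_{\mu\ey}e_{\mu\ey,\nu\ec}.
\end{align*}
By the first formula, $q_\mu-\sum_{k\geq0}p_{\mu\ey^k\eb}$
is a projection under $p_{\mu\ey^\infty}\leq z$.
So $q_\mu$ is regular off $z$.
By the second formula, $s_{\mu,\nu}-s_{\mu\eb^k,\nu\ea^k}$
is regular off $z$ for every $k$.
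The elements $s_{\mu\eb^k,\nu\ea^k}=s_{\mu,\nu}p_{\nu\ea^k}$
converge strongly to a partial isometry
with initial projection $p_{\nu\ea^\infty}$
and final projection $\inf_kq_{\mu\eb^k}$.
The latter is $p_{\mu\eb^\infty}$, because
$p_{\mu\eb^{k+1}}\leq q_{\mu\eb^k}\leq p_{\mu\eb^k}$.
Both projections are under $z$, so $s_{\mu,\nu}$ is regular off $z$.
We have also shown that $P_\ea$ and $P_\eb$ are equivalent.

The projection $p_{\ea^n}$ is minimal in $N_n$,
and $\dim p_{\ey^n}N_np_{\ey^n}=2$.
Hence the increasing spaces $P_\ea N_nP_\ea$ and $P_\ey N_nP_\ey$
have dimension at most $1$ and $2$ respectively.
This proves the rest.
\end{proof}

\begin{definition}
Let $\widetilde T$ be the $C^*$-algebra of bounded continuous functions
$f\colon[0,\infty)\to M$ such that $f(t)\in M_n$ whenever $t\leq n$.
The {\em telescope} $T\subset\widetilde T$ consists of the functions
which have a limit at infinity, and $T_0$ of those whose limit is $0$.
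For $n\geq1$ put $g_n(t)=\min\{1,\max\{0,t-n+1\}\}$.
\end{definition}

The elements $g_n$ are central in $\widetilde T$,
they satisfy $g_ng_{n+1}=g_{n+1}$,
and $(1-g_n)$ is an approximate unit of the ideal $T_0$.
By a partition of unity argument,
$T$ is generated by $1$ and the elements $g_nx$ with $x\in M_n$.
We have $T/T_0=M$.

\begin{lemma}\label{tele}
There is a separable $C^*$-algebra $T'$ with $T\subset T'\subset\widetilde T$
such that $T/T_0=M$ extends to an isomorphism $T'/T_0\cong N$.
\end{lemma}

\begin{proof}
By Lemma \ref{fd}, there is a self-adjoint $k_n\in M_n'\cap M_{n+2}$
with $\gamma_{n+1}|_{N_n}=\Ad\exp(ik_n)\circ\gamma_n$. Put
\[
\varphi_{n+1+s}=\Ad\exp(isk_n)\circ\gamma_n\qquad(n\geq1,\ 0\leq s<1).
\]
For $x\in N_n$, the function $t\mapsto\varphi_t(x)$
is continuous on $[n+1,\infty)$,
and it is constantly $x$ when $x\in M_n$.
Its product with $g_{n+2}$ belongs to $\widetilde T$.
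Modulo $T_0$, this defines a unital $*$-homomorphism
$N\to\widetilde T/T_0$ which extends $M=T/T_0$.
It is injective because $N$ is simple.
Let $T'$ be the preimage of its range.
\end{proof}

\section{Gluing two irreducible representations}\label{Sec:glue}

\begin{definition}
A {\em window} of a $C^*$-algebra $B$ is a unital $*$-homomorphism
$\iota\colon T\to B$ such that the closed projection
\[
P=\inf_n\chi_n\in B^{**},\qquad \chi_n=\iota(g_n),
\]
is non-zero and satisfies $PBP=\iota(T)P$.
\end{definition}

In this section we fix a window.
The projection $P$ commutes with $\iota(T)$ and annihilates $\iota(T_0)$.
As $M$ is simple, we may identify $PBP$ with $M$.
For a state $\psi$ of $M$, the state $b\mapsto\psi(PbP)$ of $B$
takes the value $1$ on every $\chi_n$.
So its normal extension is supported by $P$ and restricts to $\psi$ on $M$.
It follows that $PB^{**}P=M^{**}$.
In particular, $P_\ea,P_\eb,P_\ey$ are inequivalent
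minimal projections of $B^{**}$.
Let $Z$ be the central cover of their sum in $B^{**}$, so that $ZP=z$.

\begin{lemma}\label{kernel}
The irreducible representations of $B$ given by $P_\ea$, $P_\eb$ and $P_\ey$
have the same kernel.
\end{lemma}

\begin{proof}
For an ideal $I$ of $B$, the set $PIP$ is an algebraic ideal
of the simple unital algebra $M$.
Hence $P_\ee IP_\ee=0$ if and only if $PIP=0$.
\end{proof}

\begin{proposition}\label{glue}
There is a $C^*$-algebra $B'\supset B$,
generated by $B$ and a separable subalgebra, with the following properties.
\begin{enumerate}
\item $B'$ is regular off $Z$ over $B$.
\item In $B'^{**}$, the projections $P_\ea$ and $P_\eb$ are equivalent,
and $P_\ey$ is a sum of at most two minimal projections.
\item Every minimal projection of $B^{**}$ which is not equivalent to $P_\ey$
remains minimal in $B'^{**}$.
\item The inclusion $B\subset B'$ is collapsible.
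\end{enumerate}
\end{proposition}

The proof takes the next three lemmas.
Let $X$ be the norm closure of $BP$ in $B^{**}$.
It is a right Hilbert $M$-module with inner product $\xi^*\eta$, and $PX=M$.
For $b\in B$, the elements $Pb^*(\chi_n-P)bP$ of $M$ decrease,
and tend to $0$ in every state of $M$.
By Dini's theorem,
\begin{equation}\label{Dini}
\|(\chi_n-P)\xi\|\to0\qquad(\xi\in X).
\end{equation}

\begin{lemma}\label{exist}
There are a $C^*$-algebra $B'\supset B$
and an extension $\iota'\colon T'\to B'$ of $\iota$
such that $B'$ is generated by $B$ and $\iota'(T')$.
\end{lemma}

\begin{proof}
Represent $N$ unitally on a non-zero Hilbert space $H_0$,
and let $B$ act on $H_1=X\otimes_MH_0$.
By \eqref{Dini}, the operators $\chi_n$ converge strongly
to the projection onto $P\otimes H_0\cong H_0$.
On this subspace $T$ acts through $M$, and we let $T'$ act through $N$.
On the orthogonal complement the ideal $T_0$ acts non-degenerately,
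so the representation of $T$ has a unique extension to $T'$.

Let $z_P$ be the central cover of $P$,
and let $H_2$ carry a faithful normal unital representation of $(1-z_P)B^{**}$.
Here too $T_0$ acts non-degenerately, and the representation extends to $T'$.
If $b\in B$ acts as zero on $H_1$, then $bX=0$ and so $bz_P=0$.
Hence $B$ acts faithfully on $H_1\oplus H_2$.
We take for $B'$ the algebra generated on this space.
\end{proof}

From now on we compute in $B'^{**}$.
The elements $\chi_n$ and $P$ commute with $\iota'(T')$,
and we identify $\iota'(T')P$ with $N$.
For $x\in\iota'(T')$ we write
\[
x=x^\circ+xP,\qquad x^\circ=x(1-P).
\]
The element $x^\circ$ is the strong limit of
$x(1-\chi_n)\in\iota(T_0)$, so it belongs to $B^{**}$.
Consider the $C^*$-algebra
\[
\cL=\{w\in B^{**}\mid wX\subset X,\ w^*X\subset X\}.
\]
It contains $B$ and $P$, and by \eqref{Dini} it contains every $x^\circ$.

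\begin{lemma}
The algebra $B'$ satisfies {\rm (1)}, {\rm (2)} and {\rm (3)}
of Proposition \ref{glue}.
\end{lemma}

\begin{proof}
For $x\in\iota'(T')$, Lemma \ref{model} and the equality $ZP=z$
show that $xP\in N$ is regular off $Z$.
Since $x^\circ\in B^{**}$, we get (1).

The set $\cL+\spa XNX^*$ is a $*$-algebra containing $B$ and $\iota'(T')$,
and $P\cL P\subset PX=M$. Hence $PB'P=N$.
Lemma \ref{model} now gives (2),
and shows that $P_\ea$ and $P_\eb$ remain minimal.
A minimal projection as in (3) is either equivalent to one of these two,
or orthogonal to $Z$. In the second case it remains minimal by (1).
\end{proof}

The next lemma is the main step.
A similar averaging is used in \cite{KOS} to produce almost central unitaries.

\begin{lemma}\label{absorb}
The inclusion $B\subset B'$ is collapsible.
\end{lemma}

\begin{proof}
Take finite sets of contractions $G\subset B$ and $F\subset\iota'(T')$,
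and $\delta>0$. Put $G'=G\cup\{x^\circ\mid x\in F\}\subset\cL$.
We first find a suitable unitary in $B'^{**}$, and then one in $B'$.

The closed span of $XX^*$ is an ideal of $\cL$ which contains $P$.
Let $(e_\lambda)$ be an approximate unit of this ideal
which is quasi-central in $\cL$.
The difference of $e_\lambda$ and $P+(1-P)e_\lambda(1-P)$ tends to $0$ in norm.
The positive element $(1-P)e_\lambda(1-P)$ is a limit of finite sums
$\sum\xi\xi^*$ with $\xi\in(1-P)BP$.
Moreover $(1-P)BP\subset BP$, since $PBP=\iota(T)P$.
Hence there are $b_0=1$ and $b_1,\ldots,b_l\in B$,
with $Pb_jP=0$ for $j\geq1$, such that
\[
e=\sum_{j=0}^lb_jPb_j^*\qquad\text{satisfies}\qquad
\|[e,w]\|<\delta\quad(w\in G').
\]

For $k\in N$ put $K(k)=\sum_jb_jkb_j^*$, so that $K(P)=e$.
Fix $w\in G'$. We can write $[K(k),w]=\sum_j\xi_jk\eta_j^*$
with finitely many $\xi_j,\eta_j\in X$ which do not depend on $k$.
Let $\Gamma$ and $\Delta$ be the square roots of the matrices
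$(\xi_i^*\xi_j)$ and $(\eta_i^*\eta_j)$. Their entries are in $M$, and
\[
\|[K(k),w]\|=\|\Gamma(1\otimes k)\Delta\|,\qquad
\|\Gamma\Delta\|=\|[e,w]\|<\delta.
\]
If $k$ commutes with $M_n$ and $\|k\|\leq4$,
then $\|[\Gamma,1\otimes k]\|$ is bounded by a number
which tends to $0$ as $n\to\infty$.
So for all large $n$ and all such $k$,
\begin{equation}\label{central}
\|[K(k),w]\|<4\delta\qquad(w\in G').
\end{equation}
Fix such an $n$ with $\dist(xP,N_n)<\delta$ for $x\in F$.
Take $k$ from Lemma \ref{fd} (3), and put $K=K(k)$.
Since $Pb_jP=0$ for $j\geq1$, we have $KP=PK=k$.
Thus $\Ad\exp(iK)$ moves $xP$ to within $\delta$ of $M$.
It moves $x^\circ$ by less than $4\delta$, by \eqref{central}. Therefore
\begin{equation}\label{near}
\dist\big(\exp(iK)x\exp(-iK),B^{**}\big)<5\delta\qquad(x\in F).
\end{equation}

Choose a self-adjoint $\tilde k\in\iota'(T')$ with $\tilde kP=k$, and put
\[
h_m=\sum_jb_j\tilde k\chi_mb_j^*\in B',\qquad
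R_m=h_m-K=\sum_jb_j\tilde k(\chi_m-P)b_j^*.
\]
These are self-adjoint.
We have $R_m\in B^{**}$, because $\tilde k(\chi_m-P)=\tilde k^\circ\chi_m$.
Also $R_m\to0$ weak$^*$, and $\|R_mK\|\to0$ by \eqref{Dini}.
Apply Lemma \ref{HB} (2) and \eqref{central}
to a tail of the sequence of tuples $([h_m,g])_{g\in G}$.
We get a convex combination $h$ of the $h_m$ such that
\[
\|[h,g]\|<4\delta\quad(g\in G),\qquad
R=h-K\in B^{**},\qquad \|RK\|<\delta.
\]
The unitary $u=\exp(ih)\in B'$ satisfies $\|ugu^*-g\|<4\delta$ for $g\in G$, and
\[
\|u-\exp(iR)\exp(iK)\|\leq\tfrac12\|[R,K]\|<\delta.
\]
Since $\exp(iR)\in B^{**}$, it follows from \eqref{near} that
$\dist(uxu^*,B^{**})<7\delta$ for $x\in F$.
By Lemma \ref{HB} (1), $\dist(uxu^*,B)<7\delta$.
As $B$ and $\iota'(T')$ generate $B'$, this proves the lemma.
\end{proof}

Proposition \ref{glue} is now proved.

\section{Construction of windows}\label{Sec:window}

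In this section $C$ is a separable $C^*$-algebra,
and $p,q\in C^{**}$ are inequivalent minimal projections
with $\ker\pi_p=\ker\pi_q$.

\begin{proposition}\label{windows}
There are windows $\iota^t$ of $C$, indexed by $t\in\{0,1\}^{\N}$,
whose projections $P^t$ have the following properties.
\begin{enumerate}
\item $P^t_\ea=p$ and $P^t_\eb=q$ for every $t$.
\item If an irreducible representation of $C$ is non-zero
on $P^t$ and on $P^{t'}$ for some $t\neq t'$,
then it is equivalent to $\pi_p$ or to $\pi_q$.
\end{enumerate}
\end{proposition}

Let $H_p,H_q$ be the spaces of $\pi_p,\pi_q$,
and let $\xi\in H_p$, $\eta\in H_q$ be unit vectors in the ranges of $p$, $q$.
Fix a dense sequence $(c_j)$ in $C$. Put
\[
\Lambda_n=\{\ea,\eb\}\cup\big(\{\ec,\ed,\ey\}\times\{0,1\}^n\big),\qquad
W_n=\Lambda_1\times\cdots\times\Lambda_n .
\]

\begin{lemma}\label{system}
There are positive contractions $h_n\in C$
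and contractions $x^{(n)}_i\in C$, for $n\geq1$ and $i\in\Lambda_n$,
such that the following hold, where
$v_w=x^{(1)}_{w_1}\cdots x^{(n)}_{w_n}$ for $w\in W_n$.
\begin{enumerate}
\item $(x^{(n)}_i)^*x^{(n)}_j=\delta_{i,j}h_n^2$
and $h_nx^{(n+1)}_i=x^{(n+1)}_i$.
\item $v_{\ea^n}v_{\ea^n}^*\xi=\xi$ and $v_{\eb^n}v_{\eb^n}^*\eta=\eta$.
\item $\dist(v_w^*c_jv_{w'},\C h_n^2)<1/(n|W_n|^2)$
for $w,w'\in W_n$ and $j\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along with these elements, we construct a hereditary subalgebra $E_n$
on which $h_n$ acts as a unit,
and a unit vector $\eta^{(n)}\in\overline{E_nH_q}$, such that
\[
\xi\in\overline{E_nH_p},\qquad v_{\ea^n}\xi=\xi,\qquad
v_{\eb^n}\eta^{(n)}=\eta .
\]
These equalities imply (2), because the $v_w$ are contractions.
Start with $h_0=v_\emptyset=1$, $E_0=C$ and $\eta^{(0)}=\eta$.
Suppose that level $n$ has been constructed.
Put $\Lambda=\Lambda_{n+1}$, take $\delta>0$ with
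$4\delta<1/((n+1)|W_{n+1}|^2)$, and let
\[
Y=\{v_w^*c_jv_{w'}\mid w,w'\in W_n,\ j\leq n+1\}.
\]
Let $\omega_\eb$ be the vector state of $\eta^{(n)}$,
and let $\omega_i$ be that of $\xi$ for all other $i\in\Lambda$.

An irreducible representation whose range contains a non-zero compact operator
is determined by its kernel.
So neither $\pi_p(C)$ nor $\pi_q(C)$ contains one.
By Glimm's lemma (11.2.1 of \cite{D}), in each of $H_p$ and $H_q$,
every $\omega_i$ is the weak$^*$ limit of the vector states
of a weakly null net of unit vectors.
By Kadison's transitivity theorem,
$\omega_i(e)=1$ for some positive contraction $e\in E_n$.
Multiplying by $e$ and normalizing,
we may take the nets in $\overline{E_nH_p}$ and $\overline{E_nH_q}$.
Choose vectors from these nets one at a time,
correcting each slightly to make it orthogonal to the earlier ones.
We get orthonormal families $(\xi_i)_{i\in\Lambda}$ in $\overline{E_nH_p}$
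and $(\eta_i)_{i\in\Lambda}$ in $\overline{E_nH_q}$,
with $\xi_\ea=\xi$ and $\eta_\eb=\eta^{(n)}$, such that for $y\in Y$
\begin{equation}\label{frames}
|\langle y\xi_j,\xi_i\rangle-\delta_{i,j}\omega_i(y)|<\delta,\qquad
|\langle y\eta_j,\eta_i\rangle-\delta_{i,j}\omega_i(y)|<\delta.
\end{equation}

The algebra $E_n$ acts irreducibly and inequivalently
on $\overline{E_nH_p}$ and $\overline{E_nH_q}$.
By Kadison's theorem, the subalgebra of those elements of $E_n$
which are reduced by the spans of both families
maps onto $\M_{|\Lambda|}\oplus\M_{|\Lambda|}$.
Cones over matrix algebras are projective (see \cite{LP}).
So the diagonal embedding lifts to a contractive order zero map
$\theta\colon\M_{|\Lambda|}\to E_n$.
Let $f(s)=\min\{2s,1\}$, and put $d_i=f(\theta)(e_{i,\ea})$,
using the functional calculus for order zero maps \cite{WZ}. Then
\[
d_i\xi_\ea=\xi_i,\qquad d_i\eta_\ea=\eta_i,\qquad
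d_i^*d_j=\delta_{i,j}f(\theta(e_{\ea,\ea}))^2 .
\]
Let $E'\subset E_n$ be the hereditary subalgebra
generated by $(\theta(e_{\ea,\ea})-\frac12)_+$.
Each $d_i^*d_i$ acts as a unit on $E'$, and the positive contraction
$e'=2(\theta(e_{\ea,\ea})-\frac12)_+$ fixes $\xi_\ea$ and $\eta_\ea$.

Let $Q\in C^{**}$ be the sum of the two inequivalent minimal projections
given by $\xi_\ea$ and $\eta_\ea$. By \eqref{frames}, the finitely many elements
$y'=d_i^*yd_j-\delta_{i,j}\omega_i(y)1$, with $y\in Y$,
satisfy $\|Qy'Q\|<\delta$.
Apply Lemma \ref{HB} (3) to $Q$ and the elements $e'y'e'$.
For large $\lambda$, the positive contraction $h=e'(1-u_\lambda)e'\in E'$
fixes $\xi_\ea,\eta_\ea$ and satisfies $\|hy'h\|<\delta$ for all $y'$.
Put
\[
h_{n+1}=f(h),\qquad x^{(n+1)}_i=d_ih_{n+1},\qquad \eta^{(n+1)}=\eta_\ea,
\]
and let $E_{n+1}$ be the hereditary subalgebra generated by $(h-\frac12)_+$.
Then (1) holds.
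We have $x^{(n+1)}_\ea\xi=\xi$ and $x^{(n+1)}_\eb\eta^{(n+1)}=\eta^{(n)}$,
so the induction hypothesis is preserved.
Finally $\|h_{n+1}y'h_{n+1}\|<4\delta$, which gives (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{windows}]
By Lemma \ref{system} (1), for $w,w'\in W_n$, $m>n$ and
$\rho\in\Lambda_{n+1}\times\cdots\times\Lambda_m$ we have
\begin{equation}\label{rel}
v_w^*v_{w'}=\delta_{w,w'}h_n^2,\qquad
v_w^*v_{w'\rho}=\delta_{w,w'}x^{(n+1)}_{\rho_{n+1}}\cdots x^{(m)}_{\rho_m}.
\end{equation}
Fix $t$. For a path $\mu$ of length $n$, define a word $\mu^t\in W_n$ as follows.
If the $k$-th edge is $\ea$ or $\eb$, it is left unchanged.
Otherwise it is labeled by the first $k$ terms of $t$.
Define linear $*$-preserving maps $\iota_n\colon M_n\to C$
and positive contractions $\chi^t_n$ by
\[
\iota_n(e_{\mu,\nu})=v_{\mu^t}v_{\nu^t}^*,\qquad \chi^t_n=\iota_n(1).
\]
It follows from \eqref{rel} that
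\[
\iota_n(x)\iota_n(y)=\chi^t_n\iota_n(xy),\qquad
\iota_n(x)\iota_m(y)=\iota_m(xy)\quad(m>n).
\]
Hence the $\chi^t_n$ are central in the algebra
generated by $1$ and all $\iota_n(M_n)$.
In an irreducible representation of this algebra they are scalars,
and the relations $\chi^t_n\chi^t_{n+1}=\chi^t_{n+1}$ force these scalars
to be $g_n(s)$ for some $s\in[0,\infty]$.
The maps $\iota_n/g_n(s)$, for those $n$ with $g_n(s)>0$,
then become compatible unital representations of the $M_n$.
So a $*$-polynomial in the $\iota_n(x)$ has norm at most that of
the same polynomial in the $g_nx\in T$.
We get a unital $*$-homomorphism $\iota^t\colon T\to C$
with $\iota^t(g_nx)=\iota_n(x)$.
Put $P^t=\inf_n\chi^t_n$.
By Lemma \ref{system} (2), it fixes $\xi$ and $\eta$.

Let $t,t'$ be arbitrary, and let $n\geq j$.
We have $P^tc_jP^{t'}=P^t\chi^t_nc_j\chi^{t'}_nP^{t'}$.
By Lemma \ref{system} (3), this is within $1/n$ of the span of the elements
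\[
Q_{\mu,\nu}=P^tv_{\mu^t}h_n^2v_{\nu^{t'}}^*P^{t'},
\]
where $\mu,\nu$ are paths of length $n$. For $m>n$, \eqref{rel} gives
\begin{equation}\label{tail}
\chi^t_mv_{\mu^t}h_n^2v_{\nu^{t'}}^*\chi^{t'}_m
=\sum_\rho v_{\mu^t\rho}h_m^2v_{\nu^{t'}\rho}^* .
\end{equation}
Here the sum is over those $\rho$ for which $\mu^t\rho$ is a $t$-labeled path
and $\nu^{t'}\rho$ is a $t'$-labeled path.

Suppose $t=t'$.
If $r(\mu)\neq r(\nu)$, the sum is empty and $Q_{\mu,\nu}=0$.
Otherwise $Q_{\mu,\nu}=\iota_n(e_{\mu,\nu})P^t$.
Thus $P^tCP^t=\iota^t(T)P^t$, and $\iota^t$ is a window.
The minimal projections $P^t_\ea$ and $P^t_\eb$
fix $\xi$ and $\eta$ respectively, by Lemma \ref{system} (2).
This proves (1).

Suppose $t\neq t'$, and let $\pi$ be an irreducible representation
which is non-zero on $P^t$ and $P^{t'}$.
Then $\pi(P^tc_jP^{t'})\neq0$ for some $j$.
So $\pi(Q_{\mu,\nu})\neq0$ for some paths $\mu,\nu$ of a length $n$
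such that $t$ and $t'$ differ in their first $n$ terms.
No labeled letter can occur in a word $\rho$ in \eqref{tail}.
The only possible word is therefore $\ee^{m-n}$,
where $\ee\in\{\ea,\eb\}$ is the loop at $r(\mu)$.
Since $v_wh_m^2=v_wv_w^*v_w$ for $w\in W_m$,
the range of $Q_{\mu,\nu}$ lies under the projection
$p_{\mu\ee^{m-n}}$ of $M=P^tCP^t$ for every $m>n$.
Hence $\pi(p_{\mu\ee^\infty})\neq0$.
This projection is equivalent to $p$ or to $q$, which proves (2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Sec:proof}

Let $D$ be a separable unital $C^*$-algebra.
Let $\hD$ be the set of classes of irreducible representations of $D$,
and $\hD_J$ the set of classes with kernel $J$. Note that $|\hD|\leq\cc$.
For $\sigma\in\hD$, fix a minimal projection $p_\sigma\in D^{**}$
which gives $\sigma$, and let $z_\sigma$ be its central cover.
For $S\subset\hD$ put $z_S=\sum_{\sigma\in S}z_\sigma$.

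\begin{definition}
A pair $(B,S)$ with $D\subset B$ and $S\subset\hD$ is {\em admissible} if
\begin{enumerate}
\item[(A1)] $D\subset B$ is collapsible;
\item[(A2)] $B$ is regular off $z_S$ over $D$;
\item[(A3)] each $p_\sigma$ is a sum of at most two
minimal projections of $B^{**}$;
\item[(A4)] $z_{\hD_J}$ is central in $B^{**}$ for each $J\in\Prim D$.
\end{enumerate}
We write $(B,S)\preceq(B',S')$ if $B\subset B'$, $S\subset S'$,
and every minimal projection of $B^{**}$ under $z_S$
remains minimal in $B'^{**}$.
\end{definition}

The pair $(D,\emptyset)$ is admissible,
and a pair stays admissible when $S$ is enlarged.
By (A2), $p_\sigma$ is minimal in $B^{**}$ for $\sigma\notin S$.

\begin{lemma}\label{limit}
If $(B_\alpha,S_\alpha)$ is a $\preceq$-increasing chain of admissible pairs,
then $\big(\overline{\bigcup_\alpha B_\alpha},\bigcup_\alpha S_\alpha\big)$
is an admissible upper bound of the chain.
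\end{lemma}

\begin{proof}
Conditions (A1), (A2) and (A4) can be checked on the dense union.
So can the condition $pBp=\C p$, which gives the relation $\preceq$.
Then (A3) follows, for $\sigma$ in some $S_\alpha$ from this relation,
and for other $\sigma$ from (A2).
\end{proof}

\begin{lemma}\label{step}
Let $(B,S)$ be admissible, and let $S\subset S^+\subset\hD$ with $|S^+|<\cc$.
Let $\sigma,\tau\in S\cap\hD_J$, and let $p\leq p_\sigma$ and $q\leq p_\tau$
be inequivalent minimal projections of $B^{**}$.
Then there are $\upsilon\in\hD_J\setminus S^+$ and an admissible pair
$(B',S\cup\{\upsilon\})\succeq(B,S)$
such that $p$ and $q$ are equivalent in $B'^{**}$,
and $B'$ is generated by $B$ and a separable subalgebra.
\end{lemma}

\begin{proof}
By (A4), the restrictions of $\pi_p$ and $\pi_q$ to $D$
are direct sums of representations in $\hD_J$, so they have kernel $J$.
By Lemma \ref{coll}, $\ker\pi_p=\ker\pi_q$.

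We first pass to a separable subalgebra.
By (A3), $p_\sigma B^{**}p_\sigma$ is finite dimensional,
so it equals $p_\sigma Bp_\sigma$. The same holds for $\tau$.
Hence $p,q\in C^{**}$ for some separable $C$ with $D\subset C\subset B$.
Enlarging $C$ countably many times, we may assume that every $c\in C$
has the same norm on $Cp$ as on $Bp$, and the same norm on $Cq$ as on $Bq$.
Then $C,p,q$ satisfy the assumptions of Section \ref{Sec:window}.
Let $z'$ be the central cover of $p+q$ in $C^{**}$.

Next we choose a window which avoids $S^+$.
By (A3), for $\rho\in S^+$ the projection $p_\rho$
is a sum of at most two minimal projections of $C^{**}$.
All these minimal projections together give fewer than $\cc$
irreducible representations of $C$.
Apart from those given by $p$ and $q$,
each of them is non-zero on at most one of the projections $P^t$
of Proposition \ref{windows}.
So we can choose $t$ such that $P=P^t$ satisfies
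\begin{equation}\label{avoid}
P(1-z')\leq1-z_{S^+}.
\end{equation}

We claim that $\iota^t$ is also a window of $B$.
By \eqref{avoid} and (A2), both $P(1-z')B$ and $BP(1-z')$
are contained in $C^{**}$.
We have $pBp=\C p$, $qBq=\C q$ and $pBq=0$,
and $z'$ is in the weak$^*$ closed span of $CpC\cup CqC$.
So $z'Bz'\subset C^{**}$.
It follows that $PBP$ is contained in $PC^{**}P$,
which is the weak$^*$ closure of $\iota^t(T)P$.
Lemma \ref{HB} (4) proves the claim.

Apply Proposition \ref{glue} to this window, and let $B'$ be the result.
We have $P_\ea=p$, $P_\eb=q$, and $P_\ey\leq P(1-z')\leq1-z_{S^+}$.
By (A2), $P_\ey$ is a minimal projection of $D^{**}$,
and the representation of $B$ given by $P_\ey$
restricts to an irreducible representation $\upsilon\notin S^+$ of $D$.
By Lemma \ref{kernel}, $\upsilon\in\hD_J$.
Since $z_S$ is central in $B^{**}$ and orthogonal to $P_\ey$,
Proposition \ref{glue} (3) shows that
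the minimal projections under $z_S$ remain minimal.

It remains to check that $(B',S\cup\{\upsilon\})$ is admissible.
Condition (A1) follows from Proposition \ref{glue} (4).
The projections $z_{S\cup\{\upsilon\}}$ and $z_{\hD_J}$
are central in $B^{**}$ and dominate $P_\ea,P_\eb,P_\ey$,
so they dominate $Z$.
With Proposition \ref{glue} (1), this gives (A2).
It also gives (A4), because a central projection of $B^{**}$
which dominates $Z$ or is orthogonal to $Z$ is central in $B'^{**}$.
Finally $p_\upsilon$ is equivalent to $P_\ey$,
so (A3) follows from Proposition \ref{glue} (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $D$ is unital.
Let $\mathcal J$ be the set of $J\in\Prim D$ with $m(J)<\nu_D(J)$.
For $J\in\mathcal J$, choose $\Omega_J\subset\hD_J$ of cardinality $m(J)<\cc$,
and an element $\sigma_J\in\Omega_J$. Put
\[
\Sigma=\bigcup_{J\in\mathcal J}
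\big((\hD_J\setminus\Omega_J)\cup\{\sigma_J\}\big),
\]
and enumerate $\Sigma$ as $(\tau_\alpha)_{\alpha<\kappa}$,
where $\kappa\leq\cc$ is a cardinal.

We construct a $\preceq$-increasing chain of admissible pairs
$(A_\alpha,S_\alpha)_{\alpha\leq\kappa}$ with $S_\alpha\subset\Sigma$,
such that $|S_\alpha|$ and the density of $A_\alpha$
are at most $|\alpha|+\aleph_0$,
and every $p_{\sigma_J}$ is minimal in $A_\alpha^{**}$.
We start with $(D,\emptyset)$, and use Lemma \ref{limit} at limit ordinals.
Given $(A_\alpha,S_\alpha)$ with $\alpha<\kappa$,
let $J$ be the kernel of $\tau_\alpha$,
and add $\tau_\alpha$ and $\sigma_J$ to $S_\alpha$.
Write $p_{\tau_\alpha}$ as a sum of at most two minimal projections.
We make each of them equivalent to $p_{\sigma_J}$
by at most two applications of Lemma \ref{step},
each time taking $S^+=S\cup\Omega_J$.
The result is $(A_{\alpha+1},S_{\alpha+1})$.
The new classes $\upsilon$ lie in $\hD_J\setminus\Omega_J\subset\Sigma$.
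In particular none of them is of the form $\sigma_{J'}$.
So each $p_{\sigma_{J'}}$ stays minimal,
by (A2) before $\sigma_{J'}$ is added
and by the relation $\preceq$ afterwards.

Put $A=A_\kappa$. Then $(A,\Sigma)$ is admissible.
By Lemma \ref{coll}, $A$ is modeled on $D$,
and $I\mapsto I\cap D$ is a homeomorphism of primitive ideal spaces.
Let us count the irreducible representations $\pi$ of $A$.
Since $(1-z_\Sigma)A^{**}=(1-z_\Sigma)D^{**}$,
restriction to $D$ is a bijection from the classes with $\pi(z_\Sigma)=0$
onto $\hD\setminus\Sigma$.
If $\pi(z_\Sigma)\neq0$, then $\pi(p_{\tau_\alpha})\neq0$ for some $\alpha$.
By construction, $\pi$ is then given by the minimal projection $p_{\sigma_J}$,
where $J$ is the kernel of $\tau_\alpha$.
By (A4), the kernel of this representation meets $D$ in $J$.
Thus the classes whose kernel meets $D$ in $J$ correspond
to $\Omega_J$ if $J\in\mathcal J$, and to $\hD_J$ otherwise.
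In both cases their number is $m(J)$.

If $D$ is not unital, we apply the above to its unitization $\widetilde D$,
with the value $m(D)=1$ at the additional primitive ideal.
Let $\widetilde A$ be the result,
and let $A$ be the ideal of $\widetilde A$ generated by $D$.
It is proper by Lemma \ref{coll}.
Let $C$ be a member of the family of Definition \ref{modeled}
for $\widetilde A$, and let $\theta\colon\widetilde D\to C$ be an isomorphism
which is approximately unitarily equivalent to the inclusion.
Then $\theta(D)\subset A\cap C$, and $\theta(D)$ has codimension one in $C$.
So $\theta(D)=A\cap C$.
Hence $\widetilde A$ is the unitization of $A$,
and the algebras $A\cap C$ show that $A$ is modeled on $D$.
The other assertions pass from $\widetilde A$ to $A$.
\end{proof}

\begin{remark}
By (A2), every representation of $D$ with no irreducible subrepresentation
extends uniquely to $A$, on the same space and with the same weak closure.
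A simple separable non-elementary $D$ has such a representation
on a separable Hilbert space \cite{G}.
So all the counterexamples in Corollary \ref{cor1}
have faithful separable representations, as does Tanaka's.
Their density is exactly $\cc$,
because no counterexample to Naimark's problem
is generated by fewer than $\cc$ elements (Proposition 6 of \cite{AW}).
Together with Corollary \ref{cor2}, this shows that
the continuum hypothesis is equivalent to the existence
of an AF-algebra of density $\aleph_1$
which is a counterexample to Naimark's problem.
Without the AF condition, this equivalence is proved in \cite{T}.
\end{remark}

\begin{thebibliography}{GMPS08}

\bibitem[AW04]{AW}
Akemann, C.; Weaver, N. {\it Consistency of a counterexample to Naimark's problem.}
Proc. Natl. Acad. Sci. USA {\bf 101} (2004), 7522--7525.

\bibitem[CF23]{CF}
Calder\'on, D.; Farah, I.
{\it Can you take Akemann--Weaver's $\diamondsuit_{\aleph_1}$ away?}
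J. Funct. Anal. {\bf 285} (2023); arXiv:2006.06886.

\bibitem[D77]{D}
Dixmier, J. {\it $C^*$-algebras.} North-Holland, Amsterdam, 1977.

\bibitem[F19]{F}
Farah, I. {\it Combinatorial set theory of $C^*$-algebras.}
Springer Monographs in Mathematics. Springer, Cham, 2019.

\bibitem[FH17]{FH}
Farah, I.; Hirshberg, I.
{\it Simple nuclear $C^*$-algebras not isomorphic to their opposites.}
Proc. Natl. Acad. Sci. USA {\bf 114} (2017), 6244--6249.

\bibitem[FK10]{FK}
Farah, I.; Katsura, T. {\it Nonseparable UHF algebras I: Dixmier's problem.}
Adv. Math. {\bf 225} (2010), 1399--1430.

\bibitem[GMPS08]{GMPS}
Giordano, T.; Matui, H.; Putnam, I. F.; Skau, C. F.
{\it The absorption theorem for affable equivalence relations.}
Ergodic Theory Dynam. Systems {\bf 28} (2008), 1509--1531.

\bibitem[G61]{G}
Glimm, J. {\it Type I $C^*$-algebras.} Ann. of Math. (2) {\bf 73} (1961), 572--612.

\bibitem[K06]{K}
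Katsura, T. {\it Non-separable AF-algebras.}
Operator Algebras: The Abel Symposium 2004, 165--173. Springer, Berlin, 2006.

\bibitem[KOS03]{KOS}
Kishimoto, A.; Ozawa, N.; Sakai, S.
{\it Homogeneity of the pure state space of a separable $C^*$-algebra.}
Canad. Math. Bull. {\bf 46} (2003), 365--372.

\bibitem[LP98]{LP}
Loring, T. A.; Pedersen, G. K. {\it Projectivity, transitivity and AF-telescopes.}
Trans. Amer. Math. Soc. {\bf 350} (1998), 4313--4339.

\bibitem[O26]{O}
OpenAI. {\it A counterexample to Naimark's problem in ZFC.}
Preprint 2026, github.com/openai/math.

\bibitem[Pe79]{Pe}
Pedersen, G. K. {\it $C^*$-algebras and their automorphism groups.}
Academic Press, London, 1979.

\bibitem[Pu97]{Pu}
Putnam, I. F. {\it An excision theorem for the $K$-theory of $C^*$-algebras.}
J. Operator Theory {\bf 38} (1997), 151--171.

\bibitem[R02]{R}
R{\o}rdam, M. {\it Classification of nuclear, simple $C^*$-algebras.}
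Encyclopaedia Math. Sci. {\bf 126}, 1--145. Springer, Berlin, 2002.

\bibitem[ST17]{ST}
Suri, N.; Tomforde, M. {\it Naimark's problem for graph $C^*$-algebras.}
Illinois J. Math. {\bf 61} (2017), 479--495.

\bibitem[T26]{T}
Tanaka, R. {\it A separably representable counterexample to Naimark's problem in ZFC.}
Preprint 2026, arXiv:2609.26930.

\bibitem[V18]{V}
Vaccaro, A. {\it Trace spaces of counterexamples to Naimark's problem.}
J. Funct. Anal. {\bf 275} (2018), 2794--2816.

\bibitem[W03]{W}
Weaver, N. {\it A prime $C^*$-algebra that is not primitive.}
J. Funct. Anal. {\bf 203} (2003), 356--361.

\bibitem[WZ09]{WZ}
Winter, W.; Zacharias, J. {\it Completely positive maps of order zero.}
M\"unster J. Math. {\bf 2} (2009), 311--324.

\end{thebibliography}
\end{document}
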